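\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{ques}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\ex}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sn}[1]{\|#1\|_\infty}
\newcommand{\step}[1]{\smallskip\noindent{\em #1}}
\newcommand{\rem}{\smallskip\noindent{\bf Remark:} }

\title{Full rainbow matchings with a polylogarithmic surplus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a simple graph of maximum degree $\Delta$ is properly edge coloured, with any number of colours. We prove that if each colour appears on at least $\Delta+(\log\Delta)^{O(1)}$ edges, then some matching uses every colour exactly once. The theorem of Gao, Ramadurai, Wanless and Wormald, and its extensions by Chakraborti and Loh and by Delcourt and Postle, require a surplus that is a power of $\Delta$.

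For multigraphs in which edge multiplicities and the degrees of the colour classes are at most $\mu$, a surplus of $\mu$ times a polylogarithm of $\Delta/\mu$ suffices. This is best possible apart from the logarithmic factor. We also obtain a result on nearly perfect matchings in linear hypergraphs.
\end{abstract}

\section{Introduction}

Let $G$ be a finite loopless multigraph whose edges are coloured. The colouring is {\em proper} if each colour class is a matching. A {\em full rainbow matching} is a matching that uses each colour exactly once. We study the following question, in which the number of colours is unrestricted.

\begin{ques}\label{q:main}
Let $s(\Delta)$ be the least integer such that every properly edge coloured simple graph, with maximum degree at most $\Delta$ and at least $\Delta+s(\Delta)$ edges of each colour, has a full rainbow matching. How large is $s(\Delta)$?
\end{ques}

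The question goes back to Latin squares. A Latin square of order $n$ is a proper colouring of $K_{n,n}$ with $n$ colours, and the Ryser--Brualdi--Stein conjecture predicts a rainbow matching of size $n-1$. Hatami and Shor \cite{HS} found one of size $n-O(\log^2n)$. Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} reduced the loss to $O(\log n/\log\log n)$, and Montgomery \cite{Mon} reached $n-1$ for large $n$. Aharoni and Berger \cite{AB} conjectured more generally that $m$ matchings of size $m+1$ in a bipartite multigraph have a full rainbow matching. Pokrovskiy \cite{Pok} proved this asymptotically, and Munh\'a Correia, Pokrovskiy and Sudakov \cite{MPS} extended his result to all multigraphs. These results compare the size of a colour class with the number of colours, which may be far larger than $\Delta$.

For arbitrary colourings, a theorem of Aharoni, Berger and Meshulam \cite{ABM} implies that classes of size $2\Delta$ force a full rainbow matching, and Wdowinski \cite{Wdo} showed that this is sharp. For proper colourings of simple graphs, Gao, Ramadurai, Wanless and Wormald \cite{GRWW} proved the following. If $0\le\delta<1/4$, $0<c<(1-4\delta)/10$ and $n$ is large, then $m\le(1-n^{-c})n^{1+\delta}$ edge-disjoint matchings of size $n$ have a full rainbow matching, provided that their union has maximum degree at most $n-n^{1-c}$. They asked whether the bound on $m$ is needed. Chakraborti and Loh \cite{CL} removed it, obtaining $s(\Delta)=O(\Delta^{1-\xi})$ for some $\xi>0$, and Delcourt and Postle \cite{DP} extended this to hypergraphs. In the other direction, Wdowinski \cite{Wdo} showed that $s(\Delta)\ge3$ for infinitely many $\Delta$.

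The upper bounds in \cite{CL,DP,GRWW} come from the nibble method, which has a natural barrier at a surplus of about $\sqrt\Delta$. The same barrier appears in the work of Alon, Kim and Spencer \cite{AKS} on matchings and of Molloy and Reed \cite{MR} on list edge colouring. It also limits the sharpest form of the nibble, due to Gould and Kelly \cite{GK}. We pass this barrier and show that $s(\Delta)$ is at most polylogarithmic.

\section{Main results}

In each of the following theorems, $C$ is a sufficiently large absolute constant. We have not tried to optimise it.

\begin{thm}\label{t:simple}
Let $G$ be a properly edge coloured simple graph with maximum degree at most $\Delta$. If every colour appears on at least $\Delta+C\log^C(3\Delta)$ edges, then $G$ has a full rainbow matching.
\end{thm}

\rem In the notation of \cite{GRWW}, any number of edge-disjoint matchings of size $n$ have a full rainbow matching if their union has maximum degree at most $n-C\log^C(3n)$. In particular, this holds for any $m\le n-C\log^C(3n)$ such matchings.

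\smallskip
The theorem extends to multigraphs and to improper colourings.

\begin{thm}\label{t:multi}
Let $1\le\mu\le\Delta$, and let $G$ be an edge coloured multigraph with maximum degree at most $\Delta$. Suppose that any two vertices are joined by at most $\mu$ edges, and that no vertex meets more than $\mu$ edges of one colour. If every colour appears on at least $\Delta+C\mu\log^C(3\Delta/\mu)$ edges, then $G$ has a full rainbow matching.
\end{thm}

\rem Under the same hypotheses, Chakraborti and Loh \cite{CL} need a surplus of $(\mu/\Delta)^\xi\Delta$ for a small constant $\xi>0$. Theorem~\ref{t:multi} replaces $\xi$ by $1-o(1)$ as $\mu/\Delta\to0$. This exponent is best possible, since a surplus of $\mu-1$ is not always enough (see \S\ref{s:lower}).

\smallskip
A {\em $3$-graph} is a $3$-uniform hypergraph. It is {\em linear} if any two edges share at most one vertex. Two vertices are {\em neighbours} if some edge contains both.

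\begin{thm}\label{t:hyper}
Every linear $D$-regular $3$-graph on $n$ vertices has a matching that covers all but at most $C\log^C(3D)$ neighbours of each vertex. In particular, it misses at most $Cn\log^C(3D)/D$ vertices.
\end{thm}

\rem The bound of Alon, Kim and Spencer \cite{AKS} is $O(nD^{-1/2}\log^{3/2}D)$.

\smallskip
We do not decide whether $s(\Delta)$ is bounded. That problem is discussed in \S\ref{s:lower}.

\section{An informal outline}

This section is motivation only, and the proofs do not rely on it.

Regard an edge $uv$ of colour $a$ as the triple $\{a,u,v\}$. After some padding this gives a linear $D$-regular $3$-graph, in which we must cover the colours by a matching. Call an uncovered vertex a {\em hole}. If the holes are scattered with density $p$, then a hole lies in about $Dp^2$ edges that consist of holes. So the nibble stops at $p\approx D^{-1/2}$. However, a hole lies in about $2Dp$ edges that contain a second hole. Inserting such an edge displaces just one matching edge, and we can continue from a vertex that has been freed. Augmenting paths of this kind should exist until $p$ is close to $1/D$. Switching along short paths after a nibble is an idea from \cite{KPSY}; see also \cite{KKMO}. There are two obstacles to using it here.

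First, independent choices create imbalances of order $\sqrt D$ in sets of size $D$, and short paths may be unable to repair them. We therefore make most choices by vector balancing. Let $W$ be the operator that averages over neighbours. The rows and columns of $W$ have Euclidean norm about $D^{-1/2}$. As a result, the error $\zeta$ of a rounding step can be made to satisfy $W^2\zeta\approx1/D$, although $W\zeta$ is much larger.

Second, augmenting paths create new holes that are badly distributed. We repair this by an operation called a {\em refresh}, which exchanges old holes for evenly spread new ones at a very small cost. A refresh turns an error $\eta$ in the distribution of holes into roughly $-2W\eta$. After two refreshes only a multiple of $W^2\eta$ remains, and this can be thrown away.

The first stage of the algorithm is a balanced nibble, which reaches $p\approx D^{-1/2}$. The second stage alternates refreshes and augmentations until $p\approx1/D$. The last few colours are then inserted along paths prepared at the start.

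The balancing lemma is a local form of Banaszczyk's theorem \cite{Ban}. We derive it from the method of Guo, Fang and Lu \cite{GFL}, as simplified by Karingula and Lovett \cite{KL}. Rounding one binary digit at a time is the method of Lov\'asz, Spencer and Vesztergombi \cite{LSV}. The reweighting in the first stage is of the kind used for online matching by Blikstad, Svensson, Vintan and Wajc \cite{BSVW}.

\section{The algorithm and its analysis}

\subsection{Preliminaries}

Throughout this section, $H$ is a linear $D$-regular $3$-graph with vertex set $V$, and $D$ is sufficiently large. Put
\[
L=\lceil\log D\rceil,\qquad \eps=\frac1{100L}.
\]
We write $\Ot(x)$ for a quantity of absolute value at most $L^{O(1)}x$. Three large constants $C_1,C_2,C_3$ will be fixed in this order. The hidden exponents that determine $C_i$ depend only on the earlier constants. Products of vectors and estimates for vectors are coordinatewise. We write $\one_S$ for the indicator of $S$, and $f(S)=\sum_{v\in S}f(v)$.

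For edge weights $y$, let $Ny(v)=\sum_{e\ni v}y(e)$. For $\phi,\psi\in\R^V$ define
\[
T(\phi,\psi)(v)=\frac1{2D}\sum_{(u,u'):\,\{v,u,u'\}\in H}\phi(u)\psi(u'),\qquad W\phi=T(\phi,\one_V).
\]
The sum is over ordered pairs, so $W$ averages over the $2D$ neighbours of a vertex.

Our main tool is the following lemma. Its proof, and those of Lemmas~\ref{l:chain}, \ref{l:zones} and~\ref{l:paths}, are postponed to \S\ref{s:lemmas}.

\begin{lemma}\label{l:round}
Let $\cP$ be a finite family of nonempty sets, called items, each of size at most $k$. Repeats are allowed. Let $w\in\R^\cP$ be non-negative weights such that the items containing any one element have total weight at most $1/(20k)$. Let each item $P$ carry a vector $\phi_P$ of Euclidean norm at most $1$. Suppose that finitely many tests $f\in\R^\cP$ are given, each of one of two types:
\begin{itemize}
\item[\rm(I)] $f$ is non-negative;
\item[\rm(II)] $f(P)=\ip{a_f}{\phi_P}$, where $\|a_f\|_2\le1$.
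\end{itemize}
Suppose that, for each item $P$, at most $n$ tests have $f(P)\ne0$. Then there is a family of pairwise disjoint items of positive weight whose indicator $z$ satisfies
\[
|\ip f{z-w}|\le
\begin{cases}
\Lambda\big(\sqrt{\sn f\ip fw}+\sn f\big)&\text{for tests of type {\rm(I)},}\\
\Lambda&\text{for tests of type {\rm(II)},}
\end{cases}
\]
where $\Lambda=(2k\log(n+2))^{O(1)}$.
\end{lemma}

The total weight of the items containing an element is its {\em load}. A family of tests, events or vectors is {\em local} if each member can be given a root vertex so that two conditions hold. First, the member involves only vertices within distance $O(L)$ of its root, or items that contain such vertices. Second, each vertex is the root of at most $\exp(O(L^2))$ members. A ball of radius $O(L)$ has at most $\exp(O(L^2))$ vertices.

All families used in the algorithm are local, and all items have size $\Ot(1)$. Hence $\Lambda=\Ot(1)$ in every application. For the same reason, when we make independent random choices, the Lov\'asz local lemma lets us avoid a local family of events that each have probability $O(e^{-L^3})$. For the local lemma and the inequalities of Chernoff and Azuma, see \cite{MRbook}.

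We record three ways of using Lemma~\ref{l:round}. First, by the inequality of arithmetic and geometric means, a test of type (I) satisfies
\begin{equation}\label{e:rel}
\ip fz=(1\pm L^{-2})\ip fw+\Ot(\sn f).
\end{equation}

Second, call a $V\times V$ matrix {\em smooth} if its entries are $\Ot(1/D)$ and vanish except at pairs of neighbours. Its rows and columns then have Euclidean norm $\Ot(D^{-1/2})$. Suppose that $\phi_P\in\R^V$ and $\|\phi_P\|_1=\Ot(1)$, and put $\zeta=\sum_P(z_P-w_P)\phi_P$. If $K$ and $K'$ are smooth, then tests of type (II) on the rescaled vectors $K\phi_P$ give
\begin{equation}\label{e:smooth}
K\zeta=\Ot(D^{-1/2}),\qquad K'K\zeta=\Ot(1/D).
\end{equation}
By concatenating vectors, we can require this for $\Ot(1)$ choices of $(\phi,K,K')$ at once.

Third, suppose that each item marks some of its vertices that lie in a set $X$, and that each vertex of $X$ is marked by items of total weight $(1\pm\eps)r$. The set $R$ of vertices marked by the chosen items is called a {\em sample of $X$ with density $r$}. For any local family of non-negative vectors $f$ named in advance, \eqref{e:rel} allows us to require
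\begin{equation}\label{e:sample}
f(R)/r=(1\pm2\eps)f(X)+\Ot(\sn f/r).
\end{equation}

Samples will be used to build augmenting paths. A {\em chain} consists of disjoint sets $I_0,J_1,I_1,\dots,J_L,I_L$ and non-negative arrays $\omega_j$ on $I_{j-1}\times J_j\times I_j$ with the following properties. Here $*$ denotes summation over a coordinate.
\begin{itemize}
\item[(C1)] $\omega_j(i,u,*)$, $\omega_j(i,*,i')$ and $\omega_j(*,u,i')$ are all $\Ot(1/D)$.
\item[(C2)] $\omega_j(i,*,*)=1\pm\eps$, \ $\omega_j(*,*,i')=(1\pm\eps)\beta_j$ and $\omega_j(*,u,*)\le\kappa$.
\end{itemize}
In (C2), $\beta_1=\beta$ and $\beta_j=1$ for $j\ge2$, and the parameters $\beta,\kappa\ge1$ are $\Ot(1)$. A {\em route} is a sequence $(i_0,u_1,i_1,\dots,u_L,i_L)$. Its initial weight is $\prod_j\omega_j(i_{j-1},u_j,i_j)$. To {\em expose} a sample $R$ of $J_j$ with density $r'$ is to multiply the weight of each route by $\one_R(u_j)/r'$. A sample of $I_0$ is exposed in the same way. In our chains the elements are vertices or edges of $H$, and a route of positive weight has diameter $O(L)$ in $H$.

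\begin{lemma}\label{l:chain}
Let $r\le1$, and let $Dr$ exceed a sufficiently large power of $L$. Suppose that samples of $J_1,\dots,J_L$, with densities at least $r$, are chosen and exposed in this order. Let $\lambda(i,v)$ be the resulting total weight of the routes that start at $i$ and contain $v$. By imposing local requirements of the form \eqref{e:sample}, we can ensure the following.
\begin{itemize}
\item[\rm(a)] If $v\in I_L$, then $\lambda(i,v)=\Ot(1/D)$ and $\lambda(I_0,v)\in[\beta/2,2\beta]$. Also $\lambda(i,I_L)\in[1/2,2]$.
\item[\rm(b)] If $v\notin I_0$, then $\lambda(i,v)=\Ot(1/(Dr))$ and $\lambda(I_0,v)=O(\beta\kappa/r)$.
\item[\rm(c)] At all times during these exposures, the weight through any element of $I_L$, or of a set $J_j$ not yet exposed, is $O(\beta\kappa)$.
\item[\rm(d)] Suppose that a sample of $I_0$ with density at least $r$ is chosen and exposed afterwards. Then the weight through each element of $I_L$ lies in $[\beta/4,4\beta]$, and the weight through any element of the chain is $O(\beta\kappa/r)$.
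\end{itemize}
\end{lemma}

\subsection{The first stage}\label{s:first}

Put $\gamma=1/120$ and $p_t=(1-\gamma)^t$. Let $\tau$ be the largest integer with $p_\tau\ge L^{C_1}D^{-1/2}$, and write $p^*=p_\tau$. Note that $\tau\le60L$.

\begin{lemma}\label{l:first}
If $C_1$ is large enough, then $H$ has a matching $M_0$ whose set $U$ of holes satisfies
\[
W\one_U=(1\pm L^{-4})p^*,\qquad W^2\one_U=p^*+\Ot(1/D),\qquad T(\one_U,\one_U)=\Ot(1/D).
\]
\end{lemma}

\begin{proof}
There will be $\tau$ rounds, each with $g=L^2$ steps. They are arranged so that the effect of each step is a linear function of the edges it chooses.

\step{Labels.}
Give each vertex an independent uniform label from $\{1,\dots,g\}$ for each round. The {\em block} of step $(t,j)$ is the set of vertices with label $j$ in round $t$. An edge is {\em scheduled} for this step if it lies in the block and its three labels are distinct in every earlier round. Thus
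\begin{equation}\label{e:key}
\text{an edge scheduled for a later step has at most one vertex in the current block.}
\end{equation}
An edge is scheduled for round $t$ with a probability $\pi_t\ge1/(2g^2)$. By symmetry, this probability is unchanged if we condition on all labels of one vertex. Put $x_t(e)=\gamma p_{t-1}/(\pi_tD)$ if $e$ is scheduled for round $t$, and $x_t(e)=0$ otherwise. Let $x=\sum_tx_t$.

We claim that, for any coefficients $c_e$, the sum $\sum_ec_ex_t(e)$ is within $\Ot(\|c\|_2/D)$ of its mean with probability $1-O(e^{-L^3})$. Treat all the labels of a vertex as one variable. The Hoeffding decomposition of $x_t(e)-\ex x_t(e)$ has no terms of order one. So it is a sum of functions $h_S=\Ot(1/D)$, over the sets $S\subseteq e$ with $|S|\ge2$, where $h_S$ depends only on the variables in $S$ and has mean zero in each of them. Since $H$ is linear, each $S$ comes from only one edge $e$, and we write $c_S=c_e$.

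Burkholder's inequality \cite{Bur} states that $\|\sum_id_i\|_k\le k(\sum_i\|d_i\|_k^2)^{1/2}$ for martingale differences $d_i$ and $k\ge2$. Order the vertices, group the sets $S$ by their last vertex, and condition on that vertex. Induction on $j$ gives
\[
\Big\|\sum_{|S|=j}c_Sh_S\Big\|_k\le k^j\Big(\sum_{|S|=j}c_S^2\sn{h_S}^2\Big)^{1/2}.
\]
The claim follows from Markov's inequality with $k=L^3$ and $j=2,3$.

The coefficients of $Nx_t(v)$ have $\|c\|_2=\sqrt D$. Those of $W^2Nx_t(v)$ are non-negative, are at most $3/(2D)$ and have sum $D$, so $\|c\|_2=O(1)$. We may therefore require
\begin{equation}\label{e:labels}
Nx_t=\gamma p_{t-1}+\Ot(D^{-1/2}),\qquad W^2Nx=1-p^*+\Ot(1/D).
\end{equation}

We need one more property of the labels. Put $\nu=1-\gamma(1-1/L)$. At any time, let $n_{uu'}$ be the number of remaining steps whose block contains exactly one of $u$ and $u'$. Let $\Psi(v)$ be the sum of $\nu^{n_{uu'}}$ over the edges $\{v,u,u'\}$ in which $u$ and $u'$ are both uncovered. Initially $\Psi(v)$ is a sum of $D$ independent terms in $[0,1]$, each with mean at most $(\nu^2+1/g)^\tau=O(p_\tau^2)$. By Chernoff's bound we may also require that initially $\Psi(v)=\Ot(1)$ for all $v$. Fix labels with these properties.

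\step{The steps.}
We maintain a matching $M$ and a vector $\xi\in\R^V$, starting from $M=\emptyset$ and $\xi=\one_V$. An edge whose step is still to come has weight $y(e)=x(e)\prod_{v\in e}\xi(v)$, and every other edge has $y(e)=0$. At each step, let $w$ be the restriction of $y$ to the edges scheduled for that step. Apply Lemma~\ref{l:round} with these edges as items, add the resulting matching $z$ to $M$, and make the replacement
\[
\xi(v)\ \longleftarrow\ \xi(v)\,\frac{1-Nz(v)}{1-Nw(v)}.
\]
Since $\xi$ vanishes on covered vertices, $M$ remains a matching.

\step{Loads.}
Let $d_t(v)=\sum_{e\ni v}x_t(e)\prod_{u\in e\setminus\{v\}}\xi(u)$, and freeze this quantity when round $t$ begins. We show by induction over the steps that
\begin{equation}\label{e:deg}
d_t(v)=\gamma p_{t-1}+\Ot(D^{-1/2})\qquad\text{for all $t$ and $v$,}
\end{equation}
with a hidden exponent that does not depend on $C_1$. This holds initially by \eqref{e:labels}.

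At the step of round $t$ whose block contains $v$, we have $Nw(v)=\xi(v)d_t(v)$. If $v$ stays uncovered, then $1/\xi(v)$ decreases by exactly $d_t(v)$. So \eqref{e:deg} implies that $1/\xi(v)=p_t+\Ot(D^{-1/2})$ for uncovered $v$ after round $t$. If $C_1$ is large, it follows that $\xi\le2/p_t$ during round $t$, that $d_t(v)\le2\gamma p_{t-1}$, and that
\begin{equation}\label{e:load}
Nw(v)=\gamma(1\pm1/L)\quad\text{for every uncovered $v$ in the current block.}
\end{equation}
In particular, the loads are at most $1/60$, as Lemma~\ref{l:round} requires.

Consider a step of round $t$, and let $t'>t$. By \eqref{e:key}, the step changes $d_{t'}(v)$ by $-\ip f{z-w}$, where
\[
f(e)=\sum_{(u,u'):\ u\in e,\ \{v,u,u'\}\in H}\frac{x_{t'}(\{v,u,u'\})\,\xi(u)\xi(u')}{1-Nw(u)}.
\]
This sum has at most three terms, so $\sn f=\Ot(1/(Dp_t))$. Also $\ip fw\le d_{t'}(v)=O(p_t)$. A test of type (I) bounds the change by $\Ot(D^{-1/2})$. There are $O(L^3)$ steps, which proves \eqref{e:deg}.

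\step{The distribution of the holes.}
The vector $N(\one_M+y)$ starts as $Nx$ and ends as $\one_V-\one_U$. By \eqref{e:key}, a step changes it by $\sum_e(z_e-w_e)\phi_e$, where
\[
\phi_e=\one_e-\sum_{v\in e}\frac1{1-Nw(v)}\sum_{e'\ni v}y(e')\one_{e'}
\]
and $e'$ runs over the edges scheduled for later steps. In round $t$ we have $\sum_{e'\ni v}y(e')=\xi(v)\sum_{t'>t}d_{t'}(v)=O(1)$, so $\|\phi_e\|_1=O(1)$. Impose \eqref{e:smooth} with $K=K'=W$ at every step. Together with \eqref{e:labels}, this gives $W\one_U=p^*+\Ot(D^{-1/2})$ and $W^2\one_U=p^*+\Ot(1/D)$. The hidden exponents do not depend on $C_1$, so the first two assertions follow.

Finally, consider $\Psi(v)$. Suppose that $u$ and $u'$ are uncovered and that only $u$ is in the current block. Their term becomes $\nu^{n_{uu'}-1}(1-Nz(u))$. By \eqref{e:load}, this would be at most its old value if $z$ were replaced by $w$. No other term can increase. So a test $f$ of type (I), with $\sn f\le3$ and $\ip fw=O(\Psi(v))$, ensures that $\Psi(v)$ increases by at most $\Ot(\sqrt{\Psi(v)}+1)$. Hence $\Psi(v)=\Ot(1)$ throughout. At the end, $\Psi(v)=D\cdot T(\one_U,\one_U)(v)$.
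\end{proof}

This proof leaves us free to add further local requirements, both on the labels and at each step. We shall do so in \S\ref{s:proof}.

\subsection{The second stage}

This subsection is devoted to the proof of the following lemma.

\begin{lemma}\label{l:second}
Let $M_0$ be as in Lemma~\ref{l:first}, and let $\cF$ be a local family of non-negative vectors in $\R^V$. Then $H$ has a matching $M$ such that every $f\in\cF$ satisfies
\begin{itemize}
\item[\rm(i)] $f(V\setminus V(M))=\Ot\big(f(V)/D+\sn f\big)$;
\item[\rm(ii)] $f(V(M_0\setminus M))\le\eps f(V)+\Ot(\sn f)$.
\end{itemize}
\end{lemma}

From now on $C_1$ is fixed, so $p^*=\Ot(D^{-1/2})$. Put
\[
\ell=L^3,\qquad\delta=\frac1{200\ell},\qquad\sigma=L^{-8},\qquad p_{\min}=\frac{L^{C_2}}D.
\]

\step{Zones.}
We set aside $\lfloor L^7/600\rfloor$ disjoint subsets of $M_0$, called {\em zones}. Each zone will be used at most once, and no other edge of $M_0$ is ever removed. Independently, each edge of $M_0$ joins any given zone with probability $3\sigma$. Its three vertices are named its $A$-vertex, $B$-vertex and $X$-vertex in a uniformly random order. Let $A_t,B_t,X_t$ be the sets of these vertices in zone $t$, and let $Y_t=A_t\cup B_t$. For $S\in\{A_t,B_t,X_t\}$ put $\chi_S=\one_S/\sigma$, and put $\chi_V=\one_V$. Define a smooth matrix $K_t$ by
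\[
K_t\phi=\one_{A_t}T(\chi_{B_t},\phi)+\one_{B_t}T(\chi_{A_t},\phi).
\]

\begin{lemma}\label{l:zones}
The zones can be chosen so that the following hold.
\begin{itemize}
\item[\rm(Z1)] $T(\chi_S,\chi_{S'})=1+\Ot(D^{-1/2})$ for any two distinct sets $S,S'$ among $V,A_1,B_1,X_1,A_2,\dots$
\item[\rm(Z2)] The vector $\eta_0=\one_U-p^*\one_V$ satisfies $\sn{K_t\eta_0}\le p^*/(2\ell)$ and $K_{t'}K_t\eta_0=\Ot(1/D)$ for all $t\ne t'$.
\item[\rm(Z3)] The set $Z$ of vertices in zones satisfies $f(Z)\le\eps f(V)+\Ot(\sn f)$ for all $f\in\cF$.
\end{itemize}
\end{lemma}

Property (Z3) already gives part (ii) of Lemma~\ref{l:second}.

\step{The invariant.}
At any time some of the holes are {\em active}, and $h$ denotes their indicator. We maintain a number $p$ and a decomposition $h=b+\eta$. With maxima taken over the unused zones, define
\[
E_0=\max_t\sn{K_tb-p\one_{Y_t}},\qquad E_1=\max_t\sn{K_t\eta},\qquad E_2=\max_{t\ne t'}\sn{K_{t'}K_t\eta}.
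\]
We shall keep
\begin{equation}\label{e:inv}
E_0\le\frac p{4\ell},\qquad E_1\le\frac p\ell,\qquad \frac{p_{\min}}4\le p\le2p^*.
\end{equation}
Initially $h=\one_U$, $p=p^*$, $b=p^*\one_V$ and $\eta=\eta_0$. By Lemma~\ref{l:zones} we then have $E_0,E_2=\Ot(1/D)$ and $E_1\le p/(2\ell)$. We describe the operations assuming \eqref{e:inv}, and verify \eqref{e:inv} afterwards. We often use the fact that $pD^{-1/2}=\Ot(1/D)$.

A vector $\zeta$ that is to be added to $\eta$ is called {\em noise} if
\[
K_t\zeta=\Ot\big(\sqrt{p/D}\big),\qquad K_{t'}K_t\zeta=\Ot(1/D)
\]
for all distinct zones $t,t'$ that are still unused when it is added. Tests of type (I), together with \eqref{e:smooth}, give the following rule.
\begin{itemize}
\item[(N)] Suppose that the items carry non-negative vectors $\phi_P\in\R^V$ with $\|\phi_P\|_1=\Ot(1)$, and that $K_t\sum_Pw_P\phi_P=O(p)$ for those zones $t$. Then we can require that $\sum_P(z_P-w_P)\phi_P$ is noise.
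\end{itemize}

\step{Refreshes.}
Take an unused zone $t$, and form a digraph whose nodes are its edges. For each edge of $H$ that consists of the $A$-vertex of a node $i$, the $B$-vertex of a node $i'$ and an active hole $u$, draw an arc from $i$ to $i'$ with label $u$. Since $H$ is linear, there are no loops, and the arcs leaving a node have distinct heads and distinct labels. Give each arc the weight $\omega=\delta/(2\sigma^2D)$.

By (Z1), the arcs labelled by a given active hole have total weight $\delta+\Ot(D^{-1/2})$. The weights leaving and entering a node are the values of $(\delta/\sigma)K_th$ at its $A$-vertex and $B$-vertex. By \eqref{e:inv}, both are at most $\rho_0=(1+2/\ell)\delta p/\sigma$.

\begin{lemma}\label{l:paths}
In this digraph, the directed paths that have at most $\ell$ arcs and no repeated label can be weighted so that each arc has total weight exactly $\omega$, and each node has total weight at most $(1+1/\ell)\rho_0+2(\ell+1)\omega$.
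\end{lemma}

For large $C_2$, the last bound is at most $(1+4/\ell)\delta p/\sigma$. Add paths consisting of a single node until every node has total weight exactly
\[
\rho=(1+5/\ell)\delta p/\sigma.
\]
To {\em switch} a path is to remove its nodes from the matching and insert its arcs. This covers its labels. It uncovers the $X$-vertices of its nodes, the $B$-vertex of its first node and the $A$-vertex of its last node.

The new holes in $Y_t$ become active, except for a few that we {\em discard} for ever. Put
\[
\theta=(\delta/\sigma)\big((p+E_0)\one_{Y_t}-K_tb\big),
\]
so that $0\le\theta\le2\delta E_0/\sigma$. For each $v\in Y_t$, a copy of the single-node path at $v$, with weight $\theta(v)$, carries the instruction to discard $v$. These copies can be taken from the weight just added, since that is at least $\delta p/(\sigma\ell)\ge4\delta E_0/\sigma$ at each node.

Regard a path as an item consisting of its labels and the vertices of its nodes. Items have size at most $5\ell$, and loads are at most $2\delta=1/(100\ell)$. A {\em refresh} applies Lemma~\ref{l:round} and switches all the chosen paths. The new holes in $X_t$ form a sample $R$ of $X_t$, in which each vertex is marked with weight exactly $\rho$. They are not yet active. Apply (N) separately to the active holes that are lost and those that are gained. The new vector of active holes is then
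\begin{align*}
h'&=(1-\delta)h+\Ot(D^{-1/2})h+\rho\one_{Y_t}-(\delta/\sigma)K_th-\theta+\zeta\\
&=(1-\delta)h+\Ot(D^{-1/2})h+(\delta/\sigma)\big((5p/\ell-E_0)\one_{Y_t}-K_t\eta\big)+\zeta,
\end{align*}
where $\zeta$ is noise. Define
\[
\eta'=(1-\delta)\eta+\zeta,\qquad b'=h'-\eta',\qquad p'=(1-\delta)p+2\delta(5p/\ell-E_0).
\]
Then $(1-\delta)p\le p'\le p$. For an unused zone $t'$, we have $K_{t'}\one_{Y_t}=(2\sigma+\Ot(D^{-1/2}))\one_{Y_{t'}}$ by (Z1), and $K_{t'}h\le2p$. Hence
\begin{equation}\label{e:E0}
E_0'\le E_0+E_2/\sigma+\Ot(1/D).
\end{equation}

By (N), we can also require that $\one_R-\rho\one_{X_t}$ is noise. When we later {\em activate} $R$, we add this noise to $\eta$, add $\rho\one_{X_t}$ to $b$, and add $\rho\sigma$ to $p$. By (Z1), this increases $E_0$ by at most $\Ot(1/D)$. A refresh and its activation together increase $p$ by
\begin{equation}\label{e:cost}
15\delta p/\ell-2\delta E_0\ \in\ [0,\,15\delta p/\ell],
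\end{equation}
where $p$ and $E_0$ are the values before the refresh.

\step{Cycles.}
As long as $p\ge p_{\min}$, we perform the following {\em cycle}. Let $\bar p$ be the value of $p$ at its start. The cycle begins with $2L+2$ refreshes, whose samples are kept inactive for the moment. During these refreshes $\bar p/2\le p\le\bar p$, so all the samples have density at least $r=\delta\bar p/(2\sigma)$. The cycle also uses $2L-1$ further zones $F_1,\dots,F_{2L-1}$.

Before the refreshes we define two chains, the second denoted by primes. The sets $X_t$ of the $2L+2$ refreshes serve, in order, as
\[
J_1,\dots,J_L,\quad J'_1,\dots,J'_L,\quad I_0,\quad I'_0.
\]
For $1\le j\le L$ let $I_j=F_j$ and $I'_j=F_{2L-j}$, so that $I_L=I'_L$. Put $\omega_j(i,u,i')=1/(2\sigma^2D)$ if $u$, the $A$-vertex of $i$ and the $B$-vertex of $i'$ form an edge of $H$, and put $\omega_j(i,u,i')=0$ otherwise. When $j=1$, use the vertex $i$ itself in place of its $A$-vertex. Define $\omega'_j$ in the same way with $A$ and $B$ interchanged. Linearity gives (C1). By (Z1), all three sums in (C2) are $1+\Ot(D^{-1/2})$, so we may take $\beta=1$ and $\kappa=2$.

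Two routes of positive initial weight, one from each chain and with the same last element, form an alternating path $P$. It has $2L-1$ edges in the matching and $2L$ disjoint edges outside it. Let $\phi_P^+$ be the indicator of the $X$-vertices of its matching edges. Let $\phi_P^-$ be the indicator of its $2L+2$ vertices that lie in none of its matching edges. If the latter vertices are holes, then switching $P$ changes the indicator of the holes by $\phi_P^+-\phi_P^-$.

Let $q=c_0r/L$, where $c_0>0$ is a small absolute constant. At any time, let $w_P$ be $q$ times the product of the current weights of the two routes, and put $\Phi^\pm=\sum_Pw_P\phi_P^\pm$. The initial vectors $\Phi_0^+$ and $\Phi_0^-$ are supported on $2L-1$ and $2L+2$ of the sets $X_t$ respectively, where they equal $q(1+\Ot(D^{-1/2}))$. So for every zone $t$ that is unused after this cycle, (Z1) gives
\begin{equation}\label{e:gain}
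K_t\Phi_0^\pm=O(p),\qquad K_t(\Phi_0^+-\Phi_0^-)=-3q\sigma\one_{Y_t}+\Ot(1/D).
\end{equation}

Now perform the refreshes, subject to the requirements of Lemma~\ref{l:chain} for both chains, and expose each sample as it is produced. Exposing a sample $R$ of $X$ with density $\rho$ changes $\Phi^\pm$ by
\[
\sum_{u\in X}(\one_R(u)-\rho)\psi_u^\pm,\qquad\text{where}\quad\psi_u^\pm=\frac1\rho\sum_{P\ni u}w_P\phi_P^\pm.
\]
Parts (a), (c) and (d) of Lemma~\ref{l:chain} show that $\sum_{P\ni u}w_P=O(q)$ just before this exposure. Hence $\|\psi_u^\pm\|_1=O(Lq/r)=O(1)$. Let each item of the refresh carry the sum of $\psi_u^\pm$ over the vertices $u$ that it marks. The weighted sum of these vectors is $\sum_u\rho\psi_u^\pm=\Phi^\pm$. By (N), the change in $\Phi^\pm$ can be made noise, provided that $K_t\Phi^\pm=O(p)$. This proviso holds at first by \eqref{e:gain}, and for large $C_2$ it survives the addition of $O(L)$ noise vectors.

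After the last exposure, every path of positive weight can be switched. Each has at most $8L$ vertices. By Lemma~\ref{l:chain}(d), the load of every vertex is $O(q/r)$, which is at most $1/(160L)$ if $c_0$ is small. Apply Lemma~\ref{l:round} with these paths as items, using (N) for $\phi^+$ and $\phi^-$.

To finish the cycle, activate the $2L+2$ samples and switch the chosen paths, declaring all new holes active. The switches change $h$ by $\Phi_0^+-\Phi_0^-$ plus $O(L)$ noise vectors. Add $\Phi_0^+-\Phi_0^-$ to $b$, add the noise to $\eta$, and subtract $3q\sigma$ from $p$. By \eqref{e:gain}, $E_0$ increases by at most $\Ot(1/D)$. We treat the activations and switches as a single update. It increases $p$, since $3q<r$. By \eqref{e:cost}, the value of $p$ at the end of the cycle is
\[
\bar p+O(L\delta\bar p/\ell)-\frac{3c_0\delta\bar p}{2L}=\big(1-\Theta(\delta/L)\big)\bar p.
\]
Therefore, after $O(L^2/\delta)=O(L^5)$ cycles we have $p_{\min}/2\le p<p_{\min}$.

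\step{The last refreshes.}
Finally perform $\lceil2L/\delta\rceil$ more refreshes, activating each sample at once. By \eqref{e:cost}, we have $p_{\min}/4\le p\le2p_{\min}$ throughout them. In total we use $O(L^6)$ zones, so there are enough.

\step{Verification of the invariant.}
The bounds on $p$ in \eqref{e:inv} have been checked. There are $\Ot(1)$ updates, and each adds $\Ot(1)$ noise vectors to $\eta$. Hence $E_2=\Ot(1/D)$ throughout. By \eqref{e:E0} and the bounds for the other updates, also $E_0=\Ot(1/D)$.

Apart from new noise, a refresh multiplies $\eta$ by $1-\delta$, and it multiplies $p$ by at least $1-\delta$. The other updates only add noise to $\eta$, and they increase $p$. Consequently
\[
\frac{E_1}p\le\frac1{2\ell}+\Ot\big((Dp_{\min})^{-1/2}\big).
\]
These estimates use \eqref{e:inv} only at earlier times, and their hidden exponents do not depend on $C_2$. So \eqref{e:inv} holds by induction if $C_2$ is large enough. Fix such a $C_2$.

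\step{The remaining holes.}
At the end, every hole is active or discarded. Let $f\in\cF$. In every refresh $\theta=\Ot(1/D)$. So by \eqref{e:rel} we can require that the holes it discards have total $f$-value $\Ot(f(V)/D+\sn f)$.

In each of the last refreshes, every vertex is uncovered with weight at most $\rho=\Ot(1/D)$. Applying \eqref{e:rel} to the holes lost and gained, we can require that after the activation
\[
\ip f{h'}\le(1-\delta/2)\ip fh+\Ot\big(f(V)/D+\sn f\big).
\]
Since $(1-\delta/2)^{2L/\delta}\le1/D$, part (i) follows. This proves Lemma~\ref{l:second}.\qed

\subsection{Proof of Theorem~\ref{t:simple}}\label{s:proof}

Colour classes of size $2\Delta$ always suffice \cite{ABM}, so we may assume that $\Delta$ is large. Put $s=\lceil(2\log\Delta)^{C_3}\rceil$ and $D=\Delta+s$. Then $s\ge L^{C_3}$ and $s=o(\eps D)$. If $C$ is large, we may delete edges so that each colour appears exactly $D$ times.

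Take $2D$ disjoint copies of $G$, with disjoint sets of colours. For each vertex $v$ of $G$, place $D-\deg(v)$ edge-disjoint perfect matchings on the $2D$ copies of $v$, each in a new colour. Call $s$ of these new colours {\em spare}. All other colours are {\em real}. Call the vertices of this graph {\em points}. Let $H$ be the $3$-graph with an edge $\{a,u,v\}$ for each edge $uv$ of colour $a$, and call this edge real or spare according to its colour. Then $H$ is linear and $D$-regular, and each point lies in $s$ spare edges. It is enough to find a matching of $H$ that covers every real colour.

\step{Preparing paths.}
We run the first stage with extra requirements on its first round. Let $Q_j$ be the set of points in the block of step $(1,j)$. For each vertex $v$ and each edge containing it, fix an order on the other two vertices, with the colour first if it is one of them. For all $j$ and $j'$, we require that the number of real edges at $v$ whose other vertices have the first-round labels $j,j'$, in this order, is within a factor $1\pm\eps/10$ of its mean. We require the same for spare edges. Each mean is zero or at least $s/g^2$, so Chernoff's bound allows this.

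Every edge scheduled for the first round has weight $\gamma g^2/D$ at its step. So in step $(1,j)$, the real edges put a load of $(1\pm\eps/5)\gamma$ on each point and each real colour in the block. The spare edges put a load of $(1\pm\eps/10)r$ on each point of $Q_j$, where now $r=\gamma s/D$. In particular, the points covered by spare edges in this step form a sample of $Q_j$ with density $r$.

For $j<2L$, let $F_j$ be the set of points covered by real edges in step $(1,j)$. For $v\in F_j$, let $c(v)$ be the colour of the edge covering $v$. Each colour in $c(F_j)$ arises from exactly two points. By \eqref{e:rel}, we can require the following whenever $j<2L\le j'\le4L$.
\begin{itemize}
\item Each real colour lies in $(1\pm\eps)2\gamma D/g^2$ edges that have one point in $F_j$ and one in $Q_{j'}$.
\item Each point lies in $(1\pm\eps)\gamma D/g^2$ edges whose colour is in $c(F_j)$ and whose other point is in $Q_{j'}$.
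\end{itemize}

We define two chains. The sets $Q_{2L},\dots,Q_{4L}$ serve, in order, as $J_1,\dots,J_L,J'_1,\dots,J'_L,I'_0$. Let $I_0$ be the set of real colours, and put $c(a)=a$ for $a\in I_0$. For $1\le j\le L$ let $I_j=F_j$ and $I'_j=F_{2L-j}$. Put
\[
\omega_j(i,u,i')=\frac{g^2}{2\gamma D}\ \text{ if }\{c(i),u,i'\}\in H,\qquad
\omega'_j(i,u,i')=\frac{g^2}{2\gamma D}\ \text{ if }\{c(i'),u,i\}\in H,
\]
and let all other entries be zero. Linearity gives (C1). The requirements above give (C2) with $\kappa=g^2/\gamma$, where $\beta=g/(2\gamma)$ for the first chain and $\beta=1/\gamma$ for the second. In steps $(1,2L),\dots,(1,4L)$, impose the requirements of Lemma~\ref{l:chain} and expose the samples. No sample of $I_0$ is taken.

Join two routes, one from each chain, whenever they have the same last element, and multiply their weights. A pair of positive weight gives a {\em path from} a real colour $a$, with edges
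\begin{equation}\label{e:path}
\{a,u_1,v_1\},\quad\{c(v_1),u_2,v_2\},\quad\dots,\quad\{c(v_{2L-1}),u_{2L},v_{2L}\}.
\end{equation}
Here $v_j\in F_j$ for $j<2L$, while $u_1,\dots,u_{2L}$ and $v_{2L}$ are covered by spare edges of $M_0$. The {\em support} of the path consists of these last $2L+1$ points, together with the vertices of the edges of $M_0$ that cover $v_1,\dots,v_{2L-1}$. It has at most $8L$ vertices.

Let $w(a)$ be the total weight of the paths from $a$, and let $w(a,v)$ be the weight of those whose support contains $v$. Parts (a) and (d) of Lemma~\ref{l:chain} give $w(a)\ge1$. We claim that
\begin{equation}\label{e:abs}
w(a,v)=\Ot(1/s),\qquad\sum_aw(a,v)=\Ot(D/s).
\end{equation}
A vertex $v$ can enter a support through at most two elements of the chains. For an element of the first chain, use part (b), noting that the second chain has weight $O(1)$ at each element of $I_L$. For an element of the second chain, the routes through it have total weight $\Ot(1/r)$ by part (d), and we apply part (a) to the first chain. Since $Dr=\gamma s$, both cases give \eqref{e:abs}.

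\step{Inserting the last colours.}
Complete the first stage. Apply Lemma~\ref{l:second} to the local family of all vectors $w(\cdot,v)$ and $w(a,\cdot)$, and let $S$ be the set of real colours not covered by $M$. Call a path {\em intact} if its support avoids $V(M_0\setminus M)$. None of the hidden exponents so far depends on $C_3$, which we now take large.

By Lemma~\ref{l:second}(ii) and \eqref{e:abs}, the paths from $a$ that are not intact have weight at most
\[
8L\eps\,w(a)+\Ot(1/s)\le w(a)/2.
\]
By Lemma~\ref{l:second}(i) and \eqref{e:abs}, we have $\sum_{a\in S}w(a,v)=\Ot(1/s)$ for every $v$.

For each $a\in S$ independently, choose an intact path from $a$ with probability proportional to its weight. For any two paths from different colours whose supports meet, consider the bad event that both are chosen. The bad events involving a given colour have total probability at most $8L\cdot\Ot(1/s)\le1/8$. So the events that share a colour with any one bad event have total probability at most $1/4$. By the asymmetric local lemma, there is a choice in which the supports are disjoint.

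Delete the spare edges from $M$. For each chosen path, delete the edges covering $v_1,\dots,v_{2L-1}$ and insert the edges \eqref{e:path}. The result is a matching that covers every real colour. Its restriction to one copy of $G$ is a full rainbow matching.\qed

\subsection{Proofs of the remaining lemmas}\label{s:lemmas}

\begin{proof}[Proof of Lemma~\ref{l:round}]
There are four steps. The first is the lemma of Karingula and Lovett \cite[Lemma~1.4]{KL}. They state it for finitely supported measures, so we repeat their argument in the form that we need.

\step{Step 1: shifts.}
Let $\mu$ be a probability measure on a compact convex set $\Omega\subset\R^d$, with barycentre $y_0$. Suppose that $\mu$ is within total variation distance $1/3$ of its translate by $6v_i$, for $1\le i\le m$. We claim that $y_0+\sum_i\pm v_i\in\Omega$ for some choice of signs.

We use induction on $m$, in all dimensions at once. The case $m=0$ is clear. Let $\mu^\pm$ be the translates of $\mu$ by $\pm3v_m$. Let $\mu'$ be the probability measure on $\R^d\times\{0,1\}$ that equals $\frac12\max(\mu^+,\mu^-)$ at height $0$ and $\frac12\min(\mu^+,\mu^-)$ at height $1$. Its barycentre is $(y_0,t_0)$ with $t_0\ge1/3$. It is supported on the compact convex set
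\[
\Omega'=\big\{(y,t):\ 0\le t\le1,\text{ and both points }y+3(c\pm t)v_m\text{ lie in $\Omega$ for some }|c|\le1-t\big\}.
\]
Sorting two pairs of numbers does not increase their $\ell_1$ distance. Hence $\mu'$ is within $1/3$ of its translate by $(6v_i,0)$ for each $i<m$. By induction, $(y,t_0)\in\Omega'$ for some $y=y_0+\sum_{i<m}\pm v_i$. The corresponding interval $[c-t_0,c+t_0]\subseteq[-1,1]$ has length at least $2/3$, so it contains $1/3$ or $-1/3$. Thus $y+v_m$ or $y-v_m$ lies in $\Omega$.

\step{Step 2: signs.}
Let $v_P$ and $a_i$ be finitely many vectors of norm at most $1$. Suppose that each $v_P$ is orthogonal to all but at most $n$ of the $a_i$. We claim that there are signs with
\begin{equation}\label{e:signs}
\Big|\Big\langle a_i,\sum_P\pm v_P\Big\rangle\Big|=O(\alpha)\quad\text{for all $i$,}\qquad\text{where }\alpha=10\sqrt{\log(n+2)}.
\end{equation}
After projecting, we may assume that the $a_i$ span the space. Let $Y$ be a standard Gaussian vector conditioned on the set $\Omega=\{y:|\ip{a_i}y|\le\alpha\text{ for all }i\}$. \v Sid\'ak's inequality \cite{Sid} states that conditioning a centred Gaussian vector on an intersection of symmetric slabs does not decrease the probability of any symmetric slab. Put $v=v_P/10$. The total variation distance between $Y$ and $Y+v$ is
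\begin{align*}
1-\ex\Big[\one_\Omega(Y+v)\min\big(1,e^{-\ip Yv-\|v\|_2^2/2}\big)\Big]
&\le\pr(Y+v\notin\Omega)+\ex|\ip Yv|+\|v\|_2^2/2\\
&\le2ne^{-(\alpha-0.1)^2/2}+0.1+0.005\le1/3.
\end{align*}
So \eqref{e:signs} follows from Step 1, applied to the vectors $v_P/60$.

\step{Step 3: rounding without disjointness.}
Let $w\in[0,1]^\cP$ and let $j_0\ge0$ be an integer. We round $w$ to a vector in $[0,1]^\cP$ whose entries are multiples of $2^{-j_0}$, and which vanishes wherever $w$ does. First round $w$ down to multiples of $2^{-j}$, with $j$ so large that the effect on the tests is negligible.

Given multiples of $2^{-j}$ with $j>j_0$, let $\mathcal O$ be the set of items whose weight is an odd multiple. Change each of these weights by $\pm2^{-j}$, with signs given by Step 2. We use the vectors $v_P=(\one_{\{P\}},\phi_P)/\sqrt2$ for $P\in\mathcal O$. The vectors $a_i$ are $(0,a_f)$ for tests of type (II), and $(f|_{\mathcal O}/\|f|_{\mathcal O}\|_2,0)$ for tests of type (I) with $f|_{\mathcal O}\ne0$. Then decrease $j$ by one and repeat.

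A test of type (II) changes by $O(\alpha2^{-j_0})$ in total. For a test of type (I), let $F$ be the largest value that it takes during the process. At level $j$ we have $\|f|_{\mathcal O}\|_2^2\le2^j\sn fF$, so the changes sum to $O(\alpha\sqrt{\sn fF})$ in absolute value. It follows that $F=O(\ip fw+\alpha^2\sn f)$. So the total change is $O(\alpha^2)\big(\sqrt{\sn f\ip fw}+\sn f\big)$.

\step{Step 4: disjointness.}
Append $\one_P/\sqrt k$ to $\phi_P$ and rescale, so that the loads become multiples of tests of type (II). Apply Step 3 with $m=2^{j_0}=(2k\log(n+2))^{O(1)}$, where $m$ is so large that the new weights $w'$ have loads at most $1/(10k)$. Delete the items of weight zero. The items that meet a given item now have total weight at most $1/10$, so there are at most $m$ of them. Partition the items greedily into at most $m^2+1$ classes, so that no two items of a class meet each other or a common item.

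We process the classes in turn, writing $y$ for the current weights. Round the weights in the current class to values $z_P\in\{0,1\}$, using Step 3 with $j_0=0$. For each $P$ in the class, multiply the weight of every unprocessed item that meets $P$ by $(1-z_P)/(1-y_P)$. An item of weight zero is never chosen, so the chosen items are disjoint. By induction, unprocessed items satisfy $y\le2w'$. Indeed, the product of $1-2w'_P$ over the items $P$ that meet a given item is at least $4/5$.

Processing a class changes the weight vector by $\sum_P(z_P-y_P)u_P$, where
\[
u_P=\one_{\{P\}}-\frac1{1-y_P}\sum_{P'}y_{P'}\one_{\{P'\}}
\]
and $P'$ runs over the other unprocessed items that meet $P$. Note that $\|u_P\|_1\le2$. For tests of type (II), we apply Step 3 with the vectors $\frac12\sum_{P'}u_P(P')\phi_{P'}$. For a test of type (I), write $\ip f{u_P}=f(P)-f^-(P)$ and use both $f$ and $f^-$ as tests. We have $0\le f^-\le\sn f$, and the $y$-weighted sums of $f$ and $f^-$ over the class are at most $2\ip f{w'}$. Each item is involved in $O(mn)$ of the new tests. Adding the errors over all classes proves the lemma.
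\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
Let $\vartheta=\Ot(1/D)$ bound the quantities in (C1). Let $R_j$ be the sample of $J_j$, with density $r_j$. Exposing it replaces the matrix $\omega_j(i,*,i')$ by
\[
\Pi_j(i,i')=\frac1{r_j}\sum_{u\in R_j}\omega_j(i,u,i').
\]
By \eqref{e:sample}, we can require that $\Pi_j$ has row sums $1\pm4\eps$ and column sums $(1\pm4\eps)\beta_j$. Then every product of consecutive matrices, exposed or not, has row sums in $[1/2,2]$. Its column sums lie in $[\beta/2,2\beta]$ if it includes the first matrix, and in $[1/2,2]$ otherwise. Together with (C2), this gives (c) and all the bounds on sums in (a) and (b). It also gives $\lambda(i,v)\le4\vartheta/r$ for $v\notin I_0$, because the entries of $\Pi_j$ and the numbers $\omega_j(i,u,*)/r_j$ are at most $\vartheta/r$.

Let $m_j$ be the largest entry of $\Pi_1\cdots\Pi_j$, with $m_0=1$. Given the earlier samples, each entry of this product has the form $f(R_j)/r_j$, where $f(J_j)\le2\vartheta$ and $\sn f\le\vartheta m_{j-1}$. By \eqref{e:sample}, we can require
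\[
m_j\le3\vartheta+\Ot(\vartheta m_{j-1}/r)\le3\vartheta+m_{j-1}/3.
\]
Hence $m_L\le5\vartheta+3^{-L}=\Ot(1/D)$, which completes (a).

For (d), apply \eqref{e:sample} to the vectors $\lambda(\cdot,v)$ with $v\notin I_0$, and use (a) and (b). The weight through an element of $I_0$ is at most $2/r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:zones}]
An edge of $M_0$ lies in some zone with probability at most $\eps/2$, so (Z3) follows from Chernoff's bound. For the other properties we use Azuma's inequality in the following form. Suppose that a sum has $n$ terms, each of size at most $a$ and each determined by the choices for at most three edges of $M_0$. Suppose also that each edge of $M_0$ affects at most $d$ terms. Then the sum is within $\Ot(a\sqrt{nd})$ of its mean with probability $1-O(e^{-L^3})$. All the events below are local.

By Lemma~\ref{l:first}, each vertex has $\Ot(\sqrt D)$ neighbours in $U$, and it lies in $\Ot(1)$ edges whose other two vertices are both in $U$.

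Consider the $2D$ pairs $(u,u')$ in the sum $T(\chi_S,\chi_{S'})(v)$. In all but $\Ot(\sqrt D)$ of them, $u$ and $u'$ lie in two different edges of $M_0$, and then $\ex\,\chi_S(u)\chi_{S'}(u')=1$. So the mean is $1+\Ot(D^{-1/2})$. Taking $n=2D$, $d=6$ and $a=\Ot(1/D)$ gives (Z1).

Next let $S\ne V$. The sum $T(\chi_S,\one_U)$ has mean $W\one_U-T(\one_U,\one_U)$. Here $n=\Ot(\sqrt D)$, so the deviation is $\Ot(D^{-3/4})$. With Lemma~\ref{l:first} and (Z1), this gives the first part of (Z2).

For the second part, let $S,S',S''\ne V$ and consider
\begin{equation}\label{e:two}
T\big(\chi_S,\ \chi_{S'}T(\chi_{S''},\one_U)\big)(w)=\frac1{4D^2}\sum\chi_S(w')\chi_{S'}(v)\chi_{S''}(v').
\end{equation}
The sum is over the quadruples $(w',v,v',u)$ with $\{w,w',v\}\in H$, $\{v,v',u\}\in H$ and $u\in U$. Their number is $4D^2\,W^2\one_U(w)=\Ot(D^{3/2})$. A summand has mean $1$ if $w',v,v'$ lie in three different edges of $M_0$. The exceptions are as follows.
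\begin{itemize}
\item If $w'\in U$ or $v\in U$, or if $w'$ and $v$ share an edge of $M_0$, then there are $\Ot(\sqrt D)$ choices for $(w',v)$, and then $\Ot(\sqrt D)$ choices for $(v',u)$.
\item If $v'\in U$, or if $v'$ lies in the edge of $M_0$ that covers $w'$ or $v$, then each of the $2D$ choices for $(w',v)$ leaves $\Ot(1)$ choices for $(v',u)$.
\end{itemize}
So there are $\Ot(D)$ exceptions, and \eqref{e:two} has mean $p^*+\Ot(1/D)$. By linearity, a given vertex occurs as $w'$, $v$ or $v'$ in $\Ot(\sqrt D)$ quadruples. Taking $d=\Ot(\sqrt D)$ and $a=\Ot(D^{-2})$ shows that the deviation is $\Ot(1/D)$.

It follows that $K_{t'}K_t\one_U=2\sigma p^*+\Ot(1/D)$ on $Y_{t'}$. By (Z1), the same holds for $K_{t'}K_t(p^*\one_V)$. Both vectors vanish outside $Y_{t'}$, so subtracting completes (Z2).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:paths}]
Divide the weight of each arc equally among $\ell$ layers, and build the paths one layer at a time. In layer $j$, at each node, extend the paths that arrived there in layer $j-1$ along the arcs that leave the node. We split weights as necessary, and never repeat a node or a label. Choose these extensions with the greatest possible total weight. Any unused weight on an arc in layer $j$ starts a new path.

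Fix a node. A path arriving there is forbidden to use at most $2\ell$ arcs, and these have total weight at most $2\omega$ in one layer. So either all the weight that arrived in layer $j-1$ is extended, or the paths that start there in layer $j$ have weight at most $2\omega$. In both cases, the paths that arrive in layer $j-1$ or start in layer $j$ have total weight at most $\rho_0/\ell+2\omega$. The same bound is clear for $j=1$ and $j=\ell+1$. Summing over $1\le j\le\ell+1$ proves the lemma.
\end{proof}

\section{Multigraphs}

We deduce Theorem~\ref{t:multi} by passing to a properly coloured simple subgraph. A random subgraph would lose too much, so we use Lemma~\ref{l:round} again.

For each edge $uv$ of colour $a$, take an item that consists of the three pairs $\{a,u\}$, $\{a,v\}$ and $\{u,v\}$. Give it weight $1/(60\mu)$, so that all loads are at most $1/60$. Let it carry the vector $\one_{\{a,u,v\}}/\sqrt3$, and use the coordinates as tests of type (II). Then $k=n=3$, so $\Lambda=O(1)$.

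The chosen items are disjoint, so their edges form a properly coloured simple graph. Its maximum degree is at most $\Delta/(60\mu)+O(1)$. Each colour appears on at least
\[
\frac\Delta{60\mu}+\frac C{60}\log^C(3\Delta/\mu)-O(1)
\]
of its edges. If $C$ is large enough in terms of the constant in Theorem~\ref{t:simple}, then that theorem gives a full rainbow matching.\qed

\section{Hypergraphs}

Theorem~\ref{t:hyper} is trivial for bounded $D$. For large $D$, apply Lemmas~\ref{l:first} and~\ref{l:second}, taking $\cF$ to be the indicators of the neighbourhoods of the vertices. Each has $f(V)=2D$ and $\sn f=1$, so every vertex has $\Ot(1)$ uncovered neighbours. Each uncovered vertex lies in $2D$ neighbourhoods, which gives the second assertion.\qed

\section{Lower bounds and an open problem}\label{s:lower}

Theorems~\ref{t:multi} and~\ref{t:hyper} are sharp apart from their logarithmic factors.

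For Theorem~\ref{t:multi} we use a special case of a construction of Wdowinski \cite{Wdo}. Let $\Delta=2j\mu$, and replace each edge of $K_{2j+1}$ by $\mu$ parallel edges. Take $\Delta+\mu-1$ disjoint copies of this multigraph, and let the copies of each edge form one colour class. The colouring is proper, and each class has $\Delta+\mu-1$ edges. There are $j(\Delta+\mu)$ colours, but a matching has at most $j(\Delta+\mu-1)$ edges. So there is no full rainbow matching.

For Theorem~\ref{t:hyper}, let $3$ divide $D$ and take disjoint Steiner triple systems of order $2D+1$. Every matching misses a vertex of each system, and so it misses at least $n/(2D+1)$ vertices.

It remains open whether the logarithmic factors can be removed, and in particular whether $s(\Delta)$ in Question~\ref{q:main} is bounded. A positive answer would be a strong statement. Given lists of colours on the edges of a simple graph, take one copy of the vertex set for each colour. For each edge $e$, form a class from the copies of $e$ in the colours of its list. A full rainbow matching is then a proper colouring from the lists. Hence the list chromatic index is at most $\Delta+s(\Delta)$, and a bound $s(\Delta)=O(1)$ would prove the List Edge Colouring Conjecture for simple graphs up to an additive constant. Our method cannot give this, since it uses paths of logarithmic length and loses a logarithmic factor at each rounding step.

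\end{document}
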